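\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,hmargin=1.12in,vmargin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S}
\newcommand{\Hn}{\mathcal H}
\newcommand{\Q}{\mathcal Q}
\newcommand{\N}{\mathcal N}
\newcommand{\tb}{\langle t\rangle}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}
\allowdisplaybreaks[1]
\title[Anisotropic minimal graphs of superexponential growth]
{Entire anisotropic minimal graphs of superexponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

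\begin{document}

\begin{abstract}
We prove that entire anisotropic minimal graphs need not have polynomial
growth. For each $n\geq6$ we construct an even, real-analytic, uniformly
elliptic parametric integrand $\Phi$ on $\R^{n+1}$ and an entire
$\Phi$-minimal graph $u:\R^n\to\R$ for which $\log\sup_{B_R^n}|u|$ is
comparable to $R^{(n-3)^2/(n+1)}$. This gives a negative answer to the
anisotropic form of the polynomial growth question of Bombieri and Giusti.
When $n\geq8$, the integrand can be taken arbitrarily close in $C^1$ to the
Euclidean area integrand.
\end{abstract}

\maketitle

\section{Introduction}

Nonaffine entire minimal graphs over $\R^n$ exist for $n\geq8$ \cite{BDGG}.
For general elliptic parametric functionals the threshold is $n=4$. Rigidity
for $n=2,3$ is due to Jenkins \cite{Jenkins} and Simon \cite{Simon77}, and
examples were found by Mooney \cite{Mooney} for $n=6$ and by Mooney and Yang
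\cite{MYBernstein} for $n=4$. Once such graphs exist, the basic question is
how they can grow.

Slow growth is now known to be impossible. Ecker and Huisken \cite{EH} showed
that the gradient of a nonaffine entire minimal graph cannot be $o(|x|)$, and
Du and Yang \cite{DY} proved a result of this kind for integrands close to
area. Yang \cite{Yang} recently proved, for every elliptic integrand, that
the gradient of a nonaffine entire solution grows at least like a positive
power of the radius.

The opposite bound is a much older problem. The question whether every entire
minimal graph has polynomial growth goes back to Bombieri and Giusti
\cite{BG}; see also the open problems in \cite{MooneySurvey}. Simon
\cite{Simon89} obtained upper growth estimates under hypotheses on the
tangent cylinder at infinity. The anisotropic examples point in the same
direction. The solution in \cite{Mooney} is a quadratic polynomial, and the
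four-dimensional solutions in \cite{MYBernstein} grow like $R^{1+\mu}$ with
$0<\mu<1/2$. Mooney and Yang considered the possibility of fast growth in
\cite[Section 3]{MYLawson}, and found that the exponents predicted by their
foliations are bounded independently of the dimension. To our knowledge, no
entire solution of superpolynomial growth has been found for any elliptic
integrand.

We show that such solutions exist. An \emph{elliptic integrand} is a smooth,
positively one-homogeneous function
$\Phi:\R^{n+1}\setminus\{0\}\to(0,\infty)$ such that $D^2\Phi(\nu)$ is
positive definite on $\nu^\perp$ for all $\nu\in\Sn^n$. By compactness the
ellipticity is uniform. Put $\varphi(p)=\Phi(-p,1)$. The graph $\Sigma$ of
$u$ is critical for $\int_\Sigma\Phi(\nu)\,d\Hn^n$ exactly when
\begin{equation}\label{graph-equation}
\Div D\varphi(Du)=0.
\end{equation}
We write $B_R^n$ for the open ball of radius $R$ about the origin of $\R^n$.

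\begin{theorem}\label{main}
Let $n\geq6$ and $\kappa=(n-3)^2/(n+1)$. There are an even, real-analytic
elliptic integrand $\Phi$ on $\R^{n+1}$, a smooth entire solution
$u:\R^n\to\R$ of \eqref{graph-equation}, and constants $c,C>0$ such that
\begin{equation}\label{growth}
\exp(cR^\kappa)\leq\sup_{B_R^n}|u|\leq\exp(CR^\kappa)
\qquad\text{for all large }R.
\end{equation}
If $n\geq8$ and $\varepsilon>0$, then $\Phi$ can be chosen so that
$\|\Phi-1\|_{C^1(\Sn^n)}<\varepsilon$.
\end{theorem}

We have $\kappa=9/7$ for $n=6$ and $\kappa=2$ for $n=7$, and $\kappa$
increases to infinity with $n$. Thus both $\sup|u|$ and $\sup|Du|$ grow
faster than every exponential. The theorem does not decide the question for
the area functional. It shows that a polynomial bound cannot follow from
ellipticity and analyticity alone, and that such a bound, if true for area,
is destroyed by perturbations which are small in $C^1$.

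We briefly describe the mechanism; this paragraph serves only as motivation.
As in \cite{BDGG,Simon89,MYBernstein}, the level sets of $u$ follow a
foliation by minimizers around a cone $\{|x|=|y|\}\subset\R^n$. A leaf
approaches the cone at one of two rates $r^{-\gamma_1}$, $r^{-\gamma_2}$,
where $0<\gamma_1<\gamma_2$ and $\gamma_1+\gamma_2=n-3$. For area, Hardt and
Simon \cite{HS} showed that the slower rate corresponds to strict minimality
of the cone. We choose an integrand for which the slow rate occurs on one
side of the cone, the fast rate occurs on the other, and
$\gamma_2-\gamma_1=2$. For a displacement $r^{-\gamma_1}h(r,x_{n+1})$ of the
cylinder over the cone, the Jacobi equation is then, after a normalization,
Laplace's equation on $\R^4\times\R$. It has the solution
\[
h=\log a+\frac{x_{n+1}}a,\qquad a=x_{n+1}+\sqrt{r^2+x_{n+1}^2},
\]
which is increasing in $x_{n+1}$. Along the lower half of the vertical axis
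$h$ has a singularity of order $r^{-2}$, which matches the fast leaves. Along
the upper half it is regular and grows like $\log x_{n+1}$. The high level
sets therefore recede only at the rate of a power of the logarithm of their
height.

The constructions in \cite{BDGG,MYBernstein} use barriers for $u$ together
with an odd symmetry across the cone, and our graph has no such symmetry. We
work instead with the conjugate function of $u$ on the two-dimensional orbit
space. Conjugate functions are classical for minimal graphs over planar
domains \cite{JS,Calabi}. Ours is positive, vanishes on the two axes, and
solves an equation of maximal surface type. The calibration of the foliation
is a degenerate solution, whose light rays are the leaves (compare
\cite{BS}). We construct ordered barriers for the difference between the two.
The lower barrier makes the graph entire, and the upper barrier makes it
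steep.

Section~\ref{sec-conjugate} sets up the conjugate equation.
In Section~\ref{sec-foliation} we construct the integrand and its foliation,
and in Section~\ref{sec-barriers} the barriers. Theorem~\ref{main} is proved
in Section~\ref{sec-growth}.

\section{The conjugate equation}\label{sec-conjugate}

In this section we derive the conjugate equation, prove a comparison
principle for it, and solve its Dirichlet problem. Throughout the paper
$c,C,\eta$ are positive constants which may change from line to line. We
write $a\simeq b$ if $a/b$ lies between two positive constants, and
$a\sim b$ if $a/b\to1$.

We use three known facts about \eqref{graph-equation}. First, the Dirichlet
problem on a ball with smooth boundary values has a unique Lipschitz
solution. It is smooth in the interior and minimizes $\int\varphi(Du)$
\cite[Chapter 11]{GT}. Second, solutions satisfy Simon's interior gradient
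estimate \cite[Section 4]{Simon76}: for a solution in a ball $B$ with center
$x$ and radius $R$,
\begin{equation}\label{gradient-estimate}
|Du(x)|\leq\exp\Bigl(C+CR^{-1}\osc_Bu\Bigr).
\end{equation}
Third, the subgraph of a solution is calibrated, and so minimizes the
$\Phi$-perimeter in the cylinder over its domain. Hence the graph has area at
least $cR^n$ in each ball of radius $R$ which is centered on the graph and
contained in that cylinder \cite[Lemma 2.8]{DPM}. If $u$ is a solution in
$B_{2R}^n$, we can place disjoint balls of radius $R/2$ at points of the
graph over $B_R^n$ whose heights are $R$ apart. Adding their areas gives
\begin{equation}\label{oscillation}
\osc_{B_R^n}u\leq CR+CR^{1-n}\int_{B_{2R}^n}|Du|.
\end{equation}
Consequently a sequence of solutions in a ball, vanishing at the center and
with gradients bounded in $L^1_{\mathrm{loc}}$, has a subsequence which
converges smoothly on compact subsets.

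Fix integers $k,l\geq1$ with $k+l=n-2$, and write points of $\R^n$ as
$(x,y)\in\R^{k+1}\times\R^{l+1}$. A function is \emph{invariant} if it
depends only on $X=(\xi,\zeta)=(|x|,|y|)$. Set
\[
\Q=(0,\infty)^2,\qquad\Q(R)=\Q\cap\{|X|<R\},\qquad w=\xi^k\zeta^l,\qquad
\nabla^\perp u=(u_\zeta,-u_\xi).
\]
We consider elliptic integrands of the form
\begin{equation}\label{symmetry}
\Phi(x,y,\tau)=\widehat N(|y|,|x|,\tau),
\end{equation}
where $\widehat N$ is even in each of its three variables. Being a
restriction of $\Phi$, the function $\widehat N$ is an elliptic integrand on
$\R^3$. For $V\in\R^2$ let $N(V)=\widehat N(V,0)$ and $f(V)=\widehat N(V,1)$,
and let $H$ be the norm dual to $N$. Convexity gives
\begin{equation}\label{convexity}
f(V)\geq N(V),\qquad V\cdot Df(V)\geq N(V)-f(0).
\end{equation}

The unit ball of the norm dual to $\widehat N$ is smooth, uniformly convex
and symmetric under $\tau\mapsto-\tau$. A smooth even function of $\tau$ is a
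smooth function of $\tau^2$. By the implicit function theorem the boundary of
this ball is therefore $\{\tau^2=\Theta(q)\}$, where $\Theta$ is smooth in a
neighborhood of $\{H\leq1\}$ and positive exactly on $\{H<1\}$. On $\{H=1\}$
the vector $-D\Theta$ is a positive multiple of $DH$. The map $Df$ is a
diffeomorphism of $\R^2$ onto $\{H<1\}$, and its inverse is the strictly
monotone map $-D\sqrt\Theta$.

For invariant $u$ we have $\varphi(Du)=f(\nabla^\perp u)$, and
\eqref{graph-equation} says that $wDf(\nabla^\perp u)$ is curl-free in $\Q$.
The \emph{conjugate} of an invariant solution $u$ is the function $v$ with
\[
\nabla v=wDf(\nabla^\perp u),\qquad v(0)=0.
\]
It is Lipschitz on bounded sets and vanishes on both axes, since $w$ does.
Since $\nabla^\perp u$ is divergence-free, $v$ solves
\begin{equation}\label{conjugate-equation}
\N v:=\Div\mathbf V[v]=0,\qquad
\mathbf V[v]:=-(D\sqrt\Theta)(\nabla v/w).
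\end{equation}
This is the Euler--Lagrange equation of
$\int w\sqrt{\Theta(\nabla v/w)}\,dX$.

Let $v$ be locally Lipschitz in an open subset of $\Q$, with $H(\nabla v)/w$
locally bounded above by a constant less than one. We call $v$ a subsolution
if $\N v\geq0$ in distributions, and a supersolution if $\N v\leq0$. These
notions are preserved by adding constants and by the dilations
$v\mapsto\lambda^{n-1}v(\cdot/\lambda)$.

\begin{lemma}[Comparison]\label{comparison}
Let $v$ be a subsolution and $\tilde v$ a supersolution in a bounded open
subset of $\Q$, both continuous up to the boundary. If $v\leq\tilde v$ on the
boundary, then $v\leq\tilde v$.
\end{lemma}

\begin{proof}
For $\varepsilon>0$ the function $(v-\tilde v-\varepsilon)_+$ has compact
support. Testing with it gives
\[
\int_{\{v>\tilde v+\varepsilon\}}
(\mathbf V[v]-\mathbf V[\tilde v])\cdot(\nabla v-\nabla\tilde v)\leq0.
\]
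By strict monotonicity the test function has zero gradient, so it vanishes.
\end{proof}

A Lipschitz function $v$ is \emph{admissible} if it vanishes on the axes and
$H(\nabla v)\leq w$ almost everywhere. It is \emph{strictly admissible} if
moreover $H(\nabla v)\leq(1-\varepsilon)w$ for some $\varepsilon>0$. Both
classes are closed under maxima and minima.

\begin{lemma}\label{dirichlet}
Let $v^\sharp$ be strictly admissible on $\overline{\Q(R)}$. There is a
smooth invariant solution $u$ of \eqref{graph-equation} in $B_R^n$ whose
conjugate equals $v^\sharp$ on the arc $\{|X|=R\}$.
\end{lemma}

\begin{proof}
For invariant $\psi\in W^{1,1}(B_R^n)$ put
\[
I(\psi)=\int_{\Q(R)}\bigl(wf(\nabla^\perp\psi)
-\nabla v^\sharp\cdot\nabla^\perp\psi\bigr)\,dX.
\]
The integrand is at least $\varepsilon wN(\nabla^\perp\psi)$, and $I$ is
continuous in $W^{1,1}$. Take a minimizing sequence of invariant functions in
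$C^\infty(\overline{B_R^n})$. For Lipschitz $\psi$, the integral of
$\nabla v^\sharp\cdot\nabla^\perp\psi$ equals the integral of
$v^\sharp\,d\psi$ along the arc. We may therefore replace each member of the
sequence by the solution of \eqref{graph-equation} with the same boundary
values, which is invariant by uniqueness. After subtracting constants, a
subsequence converges smoothly in the interior to a solution $u$. By Fatou's
lemma, $u$ belongs to $W^{1,1}(B_R^n)$ and minimizes $I$.

Let $v$ be its conjugate. The first variation of $I$ gives
$\int(\nabla v-\nabla v^\sharp)\cdot\nabla^\perp\psi=0$ for all smooth
invariant $\psi$. Thus $v-v^\sharp$ is constant on the arc, and it vanishes
at the endpoints.
\end{proof}

\section{A foliation with two decay rates}\label{sec-foliation}

In this section we construct the integrand. From now on $n\geq6$, and
\[
\gamma_1=\frac{n-5}2,\qquad\gamma_2=\frac{n-1}2,\qquad
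\Q_1=\Q\cap\{\zeta>\xi\},\qquad\Q_2=\Q\cap\{\zeta<\xi\}.
\]
An \emph{extremal} is a critical curve of the weighted length
$\int w(X)N(\dot X)$. We study extremals through the phase-plane system of
Mooney and Yang \cite{MYLawson}, who trapped its trajectories so as to obtain
the slow rate. The fast rate will come from a shooting argument in the space
of norms. In this section and in Lemma~\ref{model}, every error bound in an
asymptotic expansion remains valid after repeated application of the scaling
derivative in the relevant variable, such as $\xi\partial_\xi$.

\begin{proposition}\label{norm}
There is a real-analytic elliptic integrand $N$ on $\R^2$, even in each
variable, which has extremals $\{\zeta=\sigma_1(\xi)\}$ in $\Q_1$ and
$\{\xi=\sigma_2(\zeta)\}$ in $\Q_2$ with the following properties. The
functions $\sigma_i$ are smooth on $[0,\infty)$, with $\sigma_i(0)=1$,
$\sigma_i'(0)=0$ and $0\leq\sigma_i'<1$, and
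\begin{equation}\label{leaf-asymptotics}
\sigma_i(\xi)=\xi+c_i\xi^{-\gamma_i}\bigl(1+O(\xi^{-\eta})\bigr)
\quad\text{as }\xi\to\infty,\qquad c_i>0.
\end{equation}
If $k,l\geq3$, then $N$ can be taken as close as we wish to
$(kV_1^2+lV_2^2)^{1/2}$, uniformly on $\Sn^1$.
\end{proposition}

\begin{proof}
We may exchange the two factors of $\R^n$. It is thus enough to obtain the
exponent $\gamma_2$ in $\Q_1$ and the exponent $\gamma_1$ in $\Q_2$.

\emph{Step 1: a family of norms.}
Let $\mathcal G$ be the convex set of functions
\[
g(Y)=Y\,G\Bigl(\frac{Y^2}{1+Y^2}\Bigr),\qquad G\in C^\infty([0,1]),\quad G>0,
\]
such that $g'>0$, $g(1)=1$ and $g'(1)=\gamma_1\gamma_2/(n-2)$. It is
preserved by the map $g\mapsto g^*$, where $g^*(Y)=1/g(1/Y)$. For
$g\in\mathcal G$ define a positive even function $\phi$ by
\begin{equation}\label{phi}
\phi(1)=\sqrt{k+l},\qquad
\frac{\phi'(z)}{\phi(z)}=\frac{lY}{k+lzY}\quad\text{when }z=g(Y).
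\end{equation}
Then $\phi-z\phi'=k\phi/(k+lzY)>0$, and
\begin{equation}\label{Y}
Y=\frac{k\phi'}{l(\phi-z\phi')},\qquad
\frac{dY}{dz}=\frac{k\phi\phi''}{l(\phi-z\phi')^2}.
\end{equation}
Hence $\phi''>0$. For $z>0$ the function $z\phi(1/z)$ satisfies \eqref{phi}
with $(k,l,g)$ replaced by $(l,k,g^*)$. It follows that
$N(V)=|V_1|\phi(V_2/V_1)$ extends to an elliptic integrand on $\R^2$, even in
each variable. It is analytic if $G$ is a polynomial, and it tends to
$(kV_1^2+lV_2^2)^{1/2}$ when $G\to1$ uniformly.

\emph{Step 2: the phase plane.}
The graph $\zeta=\sigma(\xi)$ is an extremal if
\[
\phi''(\sigma')\sigma''+\frac k\xi\phi'(\sigma')
-\frac l\sigma\bigl(\phi(\sigma')-\sigma'\phi'(\sigma')\bigr)=0.
\]
Put $P=\xi/\sigma$ and $g(Y)=\sigma'$, and let a dot denote $\xi\,d/d\xi$. By
\eqref{Y} the equation becomes
\begin{equation}\label{system}
\dot P=P\bigl(1-Pg(Y)\bigr),\qquad
\dot Y=\bigl(k+lYg(Y)\bigr)(P-Y).
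\end{equation}
The origin is a saddle. We follow the branch of its unstable manifold which
enters $\{P>0\}$, tangentially to the line $Y=kP/(k+1)$, and we call it the
trajectory. While $P<1$ it satisfies $0<Y<P$, and both coordinates increase.
It is a smooth graph $Y=Y(P)$, and the solution of
$\sigma'=g(Y(\xi/\sigma))$, $\sigma(0)=1$, is the corresponding extremal.
Either the trajectory crosses $\{P=1\}$ transversally, in which case we say
that it \emph{overshoots}, or it converges to the equilibrium $(1,1)$.

The eigenvalues at $(1,1)$ are $-1-\gamma$, where
$\gamma(n-3-\gamma)=(n-2)g'(1)$; that is, $\gamma=\gamma_1$ or $\gamma_2$.
We use the standard asymptotics at a stable node with distinct eigenvalues
\cite[Chapter 13]{CL}. A convergent trajectory satisfies
\[
(1-P,1-Y)=\xi^{-1-\gamma_i}\bigl(\mathbf c+O(\xi^{-\eta})\bigr)
\]
for $i=1$ or $2$, with $\mathbf c\ne0$ an eigenvector. By \eqref{system} this
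expansion can be differentiated, and it gives \eqref{leaf-asymptotics} with
exponent $\gamma_i$. We call the trajectory \emph{slow} if $i=1$ and
\emph{fast} if $i=2$. Computing the eigenvectors, we find
\begin{equation}\label{slopes}
\lim\frac{1-P}{1-Y}=\frac{\gamma_2}{n-2}>\frac12\quad\text{(slow)},\qquad
\lim\frac{1-P}{1-Y}=\frac{\gamma_1}{n-2}<\frac12\quad\text{(fast)}.
\end{equation}

On the parabola $Y=P^2$, $0<P<1$, we have
\begin{equation}\label{parabola}
\dot Y-2P\dot P=P^3\bigl(2+l(1-P)\bigr)\bigl(g(Y)-b_{kl}(Y)\bigr),\qquad
b_{kl}(P^2):=\frac{2P-k(1-P)}{P^2(2+l(1-P))}.
\end{equation}
Thus if
\begin{equation}\label{trapping}
g>b_{kl}\quad\text{on }(0,1),
\end{equation}
the trajectory stays in $\{P^2<Y<P\}$, and by \eqref{slopes} it is slow. In
the same way, the trajectory associated with $\Q_2$ is slow if $g^*>b_{lk}$,
that is, if
\begin{equation}\label{trapping-star}
b_{lk}(Y)\,g(1/Y)<1\qquad(0<Y<1).
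\end{equation}
On the other hand, along a convergent trajectory
$dP/dY\geq Y(1-g(Y))/((n-2)(1-Y))$. The trajectory therefore overshoots if
\begin{equation}\label{overshoot}
\int_0^1\frac{Y(1-g(Y))}{1-Y}\,dY>n-2.
\end{equation}

\emph{Step 3: shooting.}
The function $b_{kl}$ is negative near zero. It is less than one on $(0,1)$,
because $2P<k+lP^2$ there. Moreover $b_{kl}(1)=1$ and
\begin{equation}\label{gap}
b_{kl}'(1)=\frac{n-4}4>\frac{(n-5)(n-1)}{4(n-2)}=g'(1)\qquad(g\in\mathcal G).
\end{equation}
The same holds for $b_{lk}$. Hence some $g_0\in\mathcal G$ satisfies
\eqref{trapping} and \eqref{trapping-star}. Take $0<\delta'\ll\delta\ll1$.
Modify $g_0$ on $(1-\delta,1)$, keeping a positive derivative, so that it
stays below $g_0(1-\delta/2)$ up to $1-\delta'$ and rejoins $g_0$ before
$Y=1$. For small $\delta'$ this gives $g_1\in\mathcal G$ satisfying
\eqref{trapping-star} and \eqref{overshoot}. By \eqref{gap}, all these
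conditions are open in $\mathcal G$ for the $C^1$ topology on $G$. We may
thus assume that $g_0$ and $g_1$ come from polynomials.

Each $g_\lambda=(1-\lambda)g_0+\lambda g_1$, $0\leq\lambda\leq1$, satisfies
\eqref{trapping-star}. The set of $\lambda$ for which the trajectory in
$\Q_1$ overshoots is open and contains $1$. The set for which it is slow
contains $0$, and it is also open. Indeed, by \eqref{parabola} and
\eqref{gap} there is $Y_0<1$ such that the open set
$\{P^2<Y<P,\ Y>Y_0\}$ is forward invariant for every $\lambda$. By
\eqref{slopes}, the trajectory is slow exactly when it enters this set. Since
$[0,1]$ is connected, the trajectory is fast for some $\lambda$. The
corresponding norm has the required properties.

Suppose finally that $k,l\geq3$. For the function $Y$, condition
\eqref{trapping} reads $2P+2P^2+2P^3<k+lP^4$. This holds on $(0,1)$ because
$P+P^3<1+P^4$ and $2P^2<1+P^4$, and \eqref{trapping-star} holds for the same
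reason. By \eqref{gap}, the function $1+\frac{\gamma_1\gamma_2}{n-2}(Y-1)$
satisfies both conditions near $Y=1$. Interpolate between these two functions
with a cutoff $\chi$ which equals one near $Y=1$, has small support, and has
$|(Y-1)\chi'|$ small. This gives a choice of $g_0$ with $G$ as close to one
as we wish. For small $\delta$ the same is then true of every $g_\lambda$.
\end{proof}

\begin{lemma}\label{extension}
There is a real-analytic elliptic integrand $\Phi$ of the form
\eqref{symmetry} with $\widehat N(\cdot,0)=N$. It can be taken arbitrarily
close, uniformly on $\Sn^n$, to $\Phi_1=(N(|y|,|x|)^2+\tau^2)^{1/2}$.
\end{lemma}

\begin{proof}
Since $N$ is analytic, elliptic and even in each variable,
$\Phi_0(x,y)=N(|y|,|x|)$ is an elliptic integrand on $\R^n$. On $\Sn^{n-1}$
it equals $\omega(|x|^2)$ for some $\omega$ analytic on $[0,1]$. The function
$\Phi_1^2$ is $C^{1,1}$ and uniformly convex. Hence $\Phi_1-c|\cdot|$ is
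convex for some $c>0$, and $\Phi_1$ is smooth on $\Sn^n$ except possibly at
the poles.

Average $\Phi_1$ over rotations close to the identity, with a smooth kernel
invariant under conjugation by $O(n+1)$. The averages are smooth and have the
same symmetries and the same lower ellipticity bound. They converge to
$\Phi_1$ uniformly, and smoothly away from the poles. Gluing such an average
near the poles to $\Phi_1$, by a fixed symmetric cutoff, gives an elliptic
integrand $\Phi_2$ of the form \eqref{symmetry} which equals $\Phi_0$ on
$\{\tau=0\}$. On $\Sn^n$ we can write $\Phi_2=\omega(|x|^2)+\tau^2\psi$,
with $\psi$ smooth and symmetric. It remains to replace $\psi$ by a
polynomial which is close to it in $C^2$ and has the same symmetries.
\end{proof}

We fix such an integrand. The dilates of the two extremals, together with the
diagonal, foliate $\Q$. We call these curves \emph{leaves} and orient them
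outward, so that $\xi$ and $\zeta$ are nondecreasing along them. Let
$\mathbf e$ be their unit tangent field, which is continuous, and let
$q_0=DN(\mathbf e)$. Then $H(q_0)=1$, and $DH(q_0)$ and $-D\Theta(q_0)$ are
positive multiples of $\mathbf e$. Since the leaves are extremals, $wq_0$ is
curl-free in each $\Q_i$, and hence in $\Q$. Thus
\[
\nabla v_0=wq_0,\qquad v_0:=\frac{w\,X\cdot q_0}{n-1}.
\]
The function $v_0$ is admissible and homogeneous of degree $n-1$.
Integration along leaves shows that $v\leq v_0$ for every admissible $v$ on
$\overline{\Q(R)}$.

We use the coordinates
\[
r=\frac{2\xi\zeta}{\xi+\zeta},\qquad\theta=\frac{\zeta-\xi}{\zeta+\xi},
\qquad\text{so that}\quad\xi=\frac r{1+\theta},\quad\zeta=\frac r{1-\theta}.
\]
We have $r\leq|X|$, $r\simeq\min\{\xi,\zeta\}$,
$\mathbf e\cdot\nabla r\simeq1$ and $v_0\simeq rw$. In $\Q_i$, let $\rho(X)$
be the distance from the origin to the initial point of the leaf through $X$.
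Set $\rho=0$ on the diagonal. Then $(r,\rho)$ are coordinates in $\Q_i$,
smooth up to the axis, and $\rho\leq|X|\leq C(r+\rho)$. Put $t=r/\rho$ and
$\tb=1+t$. By homogeneity, in $\Q_i$ we have
\[
\theta=\theta(t),\qquad w=\rho^{n-2}w_1(t),\qquad dX=J(t)\,dr\,d\rho.
\]
Here $J$ is smooth and positive on $[0,\infty)$, and $w_1$ is increasing.
Near zero, $w_1$ is $t^k$ or $t^l$ times a smooth positive function. By
\eqref{leaf-asymptotics}, as $t\to\infty$,
\begin{equation}\label{t-asymptotics}
|\theta|=ct^{-1-\gamma_i}(1+O(t^{-\eta})),\quad
w_1=t^{n-2}(1+O(t^{-\eta})),\quad
J=c't^{-\gamma_i}(1+O(t^{-\eta})).
\end{equation}
The vector $J\nabla\rho$ is orthogonal to $\mathbf e$, and
$|\det(\nabla r,J\nabla\rho)|=1$. Thus $\nabla r$ and $J\nabla\rho$ form a
uniformly nondegenerate frame. These vectors and $q_0$ depend only on $t$,
and all their $\tb\partial_t$-derivatives are bounded.

\begin{lemma}[Cutoffs]\label{cutoff}
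There is $c_0>0$ with the following property. Let $d\geq0$ be locally
Lipschitz in an open subset of $\Q$, nondecreasing along leaves, with
$r|\nabla d|\leq c_0$. Then $v=(1-d^2)_+v_0$ satisfies $H(\nabla v)\leq w$.
\end{lemma}

\begin{proof}
Where $d<1$ we have $\nabla v/w=(1-d^2)q_0-E$ with $E=2d(v_0/w)\nabla d$.
Here $|E|\leq Cc_0d$ and $DH(q_0)\cdot E\geq0$. If $d^2\leq1/2$, Taylor's
formula gives $H(\nabla v/w)\leq1-d^2+Cc_0^2d^2$. Otherwise
$H(\nabla v/w)\leq1/2+Cc_0$.
\end{proof}

\section{Barriers}\label{sec-barriers}

In this section we construct a subsolution $v_0-W_+$ and a supersolution
$v_0-W_-$ outside a bounded set. Each consists of a central piece, in a thin
neighborhood of the diagonal, and two side pieces. The following proposition
lists the properties which we will use.

\begin{proposition}\label{barriers}
There are $R_0>0$ and continuous functions $W_\pm$ on
$\overline\Q\cap\{|X|\geq R_0\}$ with the following properties.
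\begin{enumerate}
\item[(i)] The functions $v_0-W_\pm$ are strictly admissible on bounded sets,
and $\pm\N(v_0-W_\pm)\geq0$.
\item[(ii)] We have $0\leq W_-\leq W_+\leq v_0$. The quotient $W_+/v_0$ has a
positive lower bound on each bounded set and tends to zero at infinity.
\item[(iii)] For all $L\geq1$ we have $W_-\geq r$ on
$\{\rho\leq L,\ r\geq\exp(CL^\kappa)\}$.
\item[(iv)] There is a region
$S=\{X\in\Q_1:\rho\geq\rho_0,\ t\leq T(\rho)\}$, with $\rho_0\geq R_0$ and
$T$ continuous and increasing, in which
\[
W_+=\rho^{n-1}F(\rho)^2\Omega(t)\leq CF(\rho)^2v_0,\qquad
\log\frac1{F(\rho)}\simeq\rho^\kappa,
\]
for suitable functions $F$ and $\Omega$. Moreover $W_+\geq1$ where
$t=T(\rho)$.
\end{enumerate}
\end{proposition}

We begin with the equation near the diagonal. For a function $U(r,h)$ set
\[
Q=2r^3U_r-U_h^2,\qquad
\mathcal MU=\partial_r\frac{r^3}{\sqrt Q}-\partial_h\frac{U_h}{\sqrt Q}.
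\]

\begin{lemma}[Model equation]\label{model}
There are a constant $c_*>0$ and a smooth function $v_1$ on $\Q$ such that
the following hold in the coordinates $r$ and $h=c_*r^{1+\gamma_1}\theta$.
\begin{enumerate}
\item[(a)] As $\theta\to0$,
\begin{align*}
v_1-v_0&=r^2h^2\,O(|\theta|^\eta),&
\rho^{1+\gamma_1}&=ch\,(1+O(|\theta|^\eta))&&\text{in }\Q_1,\\
v_1-v_0&=r^2h^2(1+O(|\theta|^\eta)),&
\rho^{1+\gamma_2}&=c'r^2|h|\,(1+O(|\theta|^\eta))&&\text{in }\Q_2.
\end{align*}
\item[(b)] Suppose that $U$ is smooth and $Q>0$. Suppose also that $|h|$,
$r^4/Q$, and $r^{-2}|(r\partial_r)^i\partial_h^jU|$ for $i+j\leq2$, are
bounded by a fixed power of $\log r$. Then, for large $r$, the function
$v=v_1-U$ satisfies $H(\nabla v)<w$, and $\N v$ is a positive multiple of
$\mathcal MU+O(r^{-1})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The formulas for $\rho$ follow from \eqref{t-asymptotics}, since
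$\gamma_2=\gamma_1+2$. Along the leaves in $\Q_i$ we also have
\begin{equation}\label{leaf-slope}
r\frac{d\theta}{dr}=-(1+\gamma_i)\,\theta\,(1+O(|\theta|^\eta)).
\end{equation}
The quantity $r^{1-n}\partial_\theta v_0$ is a smooth function of $\theta$
and of this slope. Hence
\[
r^{1-n}v_0=a_0+a_1\theta+a_{2,i}\theta^2+O(|\theta|^{2+\eta})
\qquad\text{in }\Q_i.
\]
Define $v_1=r^{n-1}(a_0+a_1\theta+a_{2,1}\theta^2)$. For $v=v_1-U$ write
$\nabla U=r^{n-2}(\alpha\nabla r+\beta r\nabla\theta)$. By homogeneity
$\Theta(\nabla v/w)=\widehat\Theta(\theta,\alpha,\beta)$, where
$\widehat\Theta$ is smooth near the origin. When $v=v_0$,
\[
\widehat\Theta=0,\qquad\widehat\Theta_\alpha>0,\qquad
\widehat\Theta_\beta/\widehat\Theta_\alpha=r\,d\theta/dr,
\]
because $-D\Theta(q_0)$ is a positive multiple of $\mathbf e$. On the
diagonal this gives $\widehat\Theta(0)=\widehat\Theta_\beta(0)=0$. In $\Q_1$
we have $\alpha=o(\theta^2)$ and $\beta=o(\theta)$ for $v=v_0$. Therefore
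$\widehat\Theta(\theta,0,0)=o(\theta^2)$, and by \eqref{leaf-slope}
$\widehat\Theta_{\theta\beta}(0)=-(1+\gamma_1)\widehat\Theta_\alpha(0)$.
Finally $\widehat\Theta_{\beta\beta}(0)<0$, since $\{H=1\}$ has positive
curvature. Thus there are $b_0,c_*>0$ such that
\begin{equation}\label{theta-expansion}
\widehat\Theta=b_0\bigl(2\alpha-2(1+\gamma_1)\theta\beta-c_*^{-2}\beta^2\bigr)
+\cdots.
\end{equation}
The remainder has order at least three when $\theta,\beta$ have weight one
and $\alpha$ has weight two. For $v=v_0$ in $\Q_2$ we have
$\beta=2(a_{2,1}-a_{2,2})\theta+o(\theta)$. Comparing \eqref{leaf-slope} with
\eqref{theta-expansion} gives
$2c_*^{-2}(a_{2,1}-a_{2,2})=\gamma_2-\gamma_1=2$. Since
$c_*^2r^{n-1}\theta^2=r^2h^2$, this proves (a).

For (b), put $\varepsilon=r^{-1-\gamma_1}$, so that $\varepsilon^2=r^{3-n}$
and $\varepsilon\leq r^{-3/2}$. In the coordinates $(r,h)$,
\[
\theta=\frac{\varepsilon h}{c_*},\qquad
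\beta=c_*\varepsilon\frac{U_h}{r^2},\qquad
\alpha=\varepsilon^2\Bigl(\frac{U_r}r+(1+\gamma_1)h\frac{U_h}{r^2}\Bigr).
\]
The displayed part of \eqref{theta-expansion} is then
$b_0\varepsilon^2r^{-4}Q$. Also
$w\,dX=2r^{n-1}(1+O(\theta))\,dr\,d\theta$. Hence
\[
w\sqrt{\Theta(\nabla v/w)}\,dX
=c\sqrt{Q+\varepsilon r^4\mathcal R(\varepsilon,h,U_r/r,U_h/r^2)}\;dr\,dh.
\]
As long as $\theta,\alpha,\beta$ are small, the function $\mathcal R$ is
smooth, and it and its derivatives are bounded polynomially in the last three
arguments. In particular $\Theta>0$ for large $r$. Take the first variation
of both sides with respect to $U$. The left side gives $-\N v\,dX$. The right
side gives $-c\,\mathcal MU\,dr\,dh$, up to an error whose density is
$\varepsilon$ times a power of $\log r$.
\end{proof}

We now define the central pieces by a partial Legendre transform. Let
\[
p=\frac{n+1}{2(n-3)}\in\Bigl(\frac12,\frac76\Bigr],\qquad\text{so that}\quad
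\kappa=\frac{1+\gamma_1}p,\qquad\frac1{4p}=\frac12-\frac1{1+\gamma_2}.
\]
Fix a sign $\pm$, which we often omit from the notation. With $\mu_+=2$ and
$\mu_-=1$, set
\[
A(s)=\mu_\pm s^p\exp(\pm4ps^{-1/2}),\qquad
B(s)=\frac{2p}sA(s)\,(1\mp s^{-1/2}).
\]
Then $2A'=B(1\mp s^{-1/2}+O(s^{-1}))$ as $s\to\infty$. For $r,m>0$ define
\[
s=\log m,\qquad z=\log\frac r{\sqrt m},\qquad
\Gamma(r,m)=m\bigl(2A(s)+4B(s)z\bigr).
\]
We work where $s$ is large and $|z|\leq5\log s$. For each large $r$, this
confines $m$ to an interval $[m_1(r),m_2(r)]$ which does not depend on the
sign. Let $\mathrm{err}$ denote any quantity which is $O(s^{-1}\log s)$.
Differentiation gives $r\Gamma_r=4mB$ and
$\Gamma_m=2A+2A'-2B+4(B+B')z$, and therefore
\begin{equation}\label{gamma}
\begin{aligned}
\Gamma&=2mA(1+\mathrm{err}),&\qquad
\Gamma-m\Gamma_m&=mB(1\pm s^{-1/2}+\mathrm{err}),\\
\Gamma_m&=2A(1+\mathrm{err}),&
m\Gamma_{mm}&=-B(1\pm s^{-1/2}+\mathrm{err}).
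\end{aligned}
\end{equation}
Define $U=U_\pm(r,h)$ parametrically by
\begin{equation}\label{central}
h=-\frac m{r^2}+\frac{\Gamma_m}2,\qquad
U=\frac{m^2}{r^2}+\Gamma-m\Gamma_m.
\end{equation}
This is possible because $h_m=-r^{-2}+\Gamma_{mm}/2<-r^{-2}$. We call the
domain of $U$ the \emph{central region}. It lies between two \emph{edges}.
On the edge $\mathcal E_1=\{m=m_1(r)\}$ we have $r^2=ms^{10}$ and $h\sim A$,
so $\mathcal E_1\subset\Q_1$. On the edge $\mathcal E_2=\{m=m_2(r)\}$ we have
$r^2=ms^{-10}$ and $h\sim-m/r^2$, so $\mathcal E_2\subset\Q_2$. In the
central region put
\[
W_\pm=v_0-v_1+U_\pm.
\]
Let $\partial$ denote the derivative $r\,d/dr$ along leaves.

\begin{lemma}[Central pieces]\label{central-lemma}
For large $r$ in the central region, $v=v_0-W_\pm$ is smooth and satisfies
$H(\nabla v)<w$ and $\pm\N v>0$. Moreover $W_\pm\geq r$. In its part in
$\Q_1$,
\begin{equation}\label{W-one}
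W_\pm=\frac{m^2}{r^2}+mB(1\pm s^{-1/2}+\mathrm{err}),\qquad
\partial W_\pm=\frac{2m^2}{r^2}+4mB(1+\mathrm{err}),
\end{equation}
and in its part in $\Q_2$,
\begin{equation}\label{W-two}
W_\pm=\Gamma-\tfrac14r^2\Gamma_m^2+O(m^{1-\eta}),\qquad
\partial W_\pm=4mB+\tfrac12r^2\Gamma_m^2+O(m^{1-\eta}).
\end{equation}
\end{lemma}

\begin{proof}
From \eqref{central},
\[
U_h=-2m,\qquad rU_r=\frac{2m^2}{r^2}+4mB,\qquad Q=8r^2mB.
\]
As a function of $(r,h)$, the parameter $m$ has derivatives $m_h=1/h_m$ and
$m_r=-h_r/h_m$, where $h_r=2mr^{-3}+2(B+B')/r$. The hypotheses of
Lemma~\ref{model}(b) follow. Since $\frac d{dm}(mB)=B+B'$, we compute
\[
\sqrt{8mB}\,\mathcal MU
=2r+\frac{r^2(B+B')}{2mB}\,\frac{h_r}{h_m}
+\frac1{rh_m}\Bigl(2-\frac{B+B'}B\Bigr).
\]
Multiply by $h_m$ and insert the formulas for $h_m$ and $h_r$. The terms
containing $1/r$ cancel, and \eqref{gamma} gives
\[
\sqrt{8mB}\,h_m\,\mathcal MU
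=\frac rm\Bigl(m\Gamma_{mm}+\frac{(B+B')^2}B\Bigr)
=\frac{rB}m\bigl(\mp s^{-1/2}+\mathrm{err}\bigr).
\]
Since $h_m<0$, we obtain $\pm\mathcal MU\geq s^{-C}$. Lemma~\ref{model}(b)
now gives the first assertion.

In the central region $|\theta|\leq1/r$. By \eqref{leaf-slope},
$\partial h=O(r^{-\eta})$ in $\Q_1$ and $\partial h=-2h+O(r^{-\eta})$ in
$\Q_2$. Lemma~\ref{model}(a) and \eqref{gamma} then give \eqref{W-one}. In
$\Q_2$, up to errors $O(m^{1-\eta})$, they give $W=U-r^2h^2$ and
\[
\partial W=(r\partial_r-2h\partial_h)(U-r^2h^2)
=4mB+2\Bigl(\frac mr+rh\Bigr)^2.
\]
By \eqref{central} these are the formulas \eqref{W-two}. Finally,
$W\geq mB/2$ in $\Q_1$. In $\Q_2$ the inequality $h<0$ means
$r^2\Gamma_m<2m$, so that $W\geq mA/2$. Both bounds exceed $r$.
\end{proof}

We turn to the side pieces. Parametrize the edges by $s$. By
Lemma~\ref{model}(a),
\begin{equation}\label{edges}
\begin{aligned}
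\rho^{1+\gamma_1}&\sim cA,&
\frac{d\log\rho}{ds}&\sim\frac1{\kappa s},&
\log t&=\frac s2+O(\log s)&&\text{on }\mathcal E_1,\\
\rho^{1+\gamma_2}&\sim c'm,&
\frac{d\log\rho}{ds}&\sim\frac1{1+\gamma_2},&\quad
\log t&=\frac s{4p}+O(\log s)&&\text{on }\mathcal E_2,
\end{aligned}
\end{equation}
with $c,c'$ independent of the sign. Since $d\log r/ds\to1/2$, all of $r$,
$\rho$ and $t$ eventually increase along each edge. We can thus write
$\mathcal E_i=\{t=T(\rho)\}$, with $T$ increasing, and regard the parameter
on $\mathcal E_i$ as a function $s=s(\rho)$. Outside a bounded set, $\Q$ is
the union of the central region and the two \emph{side regions}
$\Q_i\cap\{t\leq T(\rho)\}$, and these overlap only along the edges.

Fix $i$. In $\Q_i$ define
\[
\widetilde\Theta(t,\alpha,\beta)=\Theta(q_0-\alpha\nabla r-\beta J\nabla\rho).
\]
For small $\alpha,\beta$, all derivatives of this function by
$\tb\partial_t$, $\partial_\alpha$ and $\partial_\beta$ are bounded. At
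$\alpha=\beta=0$ we have $\widetilde\Theta=\widetilde\Theta_\beta=0$ and
$\widetilde\Theta_\alpha=:a(t)\simeq1$. The function $a$ converges at a power
rate as $t\to\infty$. Put
\[
\psi(t)=1\pm\frac1{\log(t+9)},\qquad
\Omega(t)=\Omega_\pm(t)=\int_0^ta\,w_1J^2\psi^2.
\]
The exponent $n-2-2\gamma_i$ equals $3$ for $i=1$ and $-1$ for $i=2$. Hence
\eqref{t-asymptotics} gives, as $t\to\infty$,
\begin{equation}\label{omega}
\begin{aligned}
\Omega&\sim ct^4,&\frac{t\Omega'}\Omega&=4+O\Bigl(\frac1{\log t}\Bigr)
&&\text{in }\Q_1,\\
\Omega&\sim c'\log t,&\quad\frac\Omega{t\Omega'}&=\log t+O(\log\log t)
&&\text{in }\Q_2,
\end{aligned}
\end{equation}
again with $c,c'$ independent of the sign. In the side region define
\begin{equation}\label{side}
W_\pm=\rho^{n-1}F(\rho)^2\Omega(t),
\end{equation}
where $F=F_\pm>0$ is determined by requiring $W_\pm$ to be continuous across
$\mathcal E_i$.

By Lemma~\ref{central-lemma}, $W\sim mB$ on $\mathcal E_1$ and $W\sim2mA$ on
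$\mathcal E_2$. Together with \eqref{edges} and \eqref{omega}, this gives
\begin{equation}\label{FT}
F^2T^2\simeq BA^{-2}s^{-10}\quad\text{in }\Q_1,\qquad
F^2T^2\simeq Bs^{-10}\quad\text{in }\Q_2.
\end{equation}
Along the edges, the first two $s$-derivatives of $\log W$, $\log\rho$ and
$\log\Omega(t)$ are bounded. This follows from the explicit formulas
\eqref{central} and the differentiable expansions in \eqref{t-asymptotics}
and Lemma~\ref{model}(a). Since $d\log\rho/ds\geq c/s$, in both side regions
we have, with $s=s(\rho)$,
\begin{equation}\label{F-bounds}
|\rho\partial_\rho\log F|\leq Cs,\quad
|(\rho\partial_\rho)^2\log F|\leq Cs^3,\quad
F^2\tb^2\leq Cs^{-9},\quad\log(t+9)\leq Cs.
\end{equation}

\begin{lemma}[Side pieces]\label{side-lemma}
For large $\rho$, the function $v=v_0-W_\pm$ is strictly admissible on
bounded subsets of the side regions, and $\pm\N v>0$ there.
\end{lemma}

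\begin{proof}
We have $\nabla v/w=q_0-\alpha\nabla r-\beta J\nabla\rho$, where by
\eqref{side}
\[
\alpha=aF^2J^2\psi^2,\qquad\beta=aF^2J\psi^2Z,\qquad
Z=\Bigl(n-1+\frac{2\rho F'}F\Bigr)\frac\Omega{\Omega'}-t.
\]
The quotient $\Omega/\Omega'$ is smooth up to $t=0$. It and its
$\tb\partial_t$-derivative are bounded by $C\tb\log(t+9)$. Regarding $Z$ as a
function of $(t,\rho)$, we obtain from \eqref{F-bounds}
\[
|Z|+\tb|\partial_tZ|\leq Cs^2\tb,\qquad|\rho\partial_\rho Z|\leq Cs^4\tb.
\]
In particular $\alpha$ and $\beta$ are small. The difference
$\widetilde\Theta-a\alpha$ is a quadratic form in $(\alpha,\beta)$, while
$\widetilde\Theta_\alpha-a$ and $\widetilde\Theta_\beta$ are linear forms.
Their coefficients are smooth functions of $(t,\alpha,\beta)$ with the same
bounds as $\widetilde\Theta$. Since $J$ is bounded, it follows that
\[
\widetilde\Theta=(aFJ\psi)^2(1+E_1),\qquad
J\,\partial_\alpha\sqrt{\widetilde\Theta}=\frac{1+E_2}{2F\psi},\qquad
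\partial_\beta\sqrt{\widetilde\Theta}=E_3,
\]
where
\[
|E_j|+\tb|\partial_tE_j|\leq Cs^4F^2\tb^2\quad(j=1,2),\qquad
\tb|\partial_tE_3|+|\rho\partial_\rho E_3|\leq Cs^4F\tb.
\]
The last estimate uses also that
$|\rho\partial_\rho E_1|\leq Cs^6F^2\tb^2\leq C$. The formula for
$\widetilde\Theta$ gives strict admissibility on bounded sets.

By \eqref{conjugate-equation},
$\mathbf V[v]\cdot\nabla r=\partial_\alpha\sqrt{\widetilde\Theta}$ and
$\mathbf V[v]\cdot J\nabla\rho=\partial_\beta\sqrt{\widetilde\Theta}$. We
compute the divergence in the coordinates $(r,\rho)$ and express the result
in terms of $(t,\rho)$. This gives
\[
2\rho FJ\,\N v=\partial_t\frac{1+E_2}\psi+2F(\rho\partial_\rho-t\partial_t)E_3
=\Bigl(\frac1\psi\Bigr)'+O(s^4F^2\tb).
\]
By \eqref{F-bounds} the error is $O(s^{-5}\tb^{-1})$, whereas
$\pm(1/\psi)'\geq cs^{-2}\tb^{-1}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{barriers}]
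All statements below are made outside a sufficiently large ball. For (i), it
remains to examine the edges. By \eqref{W-one}, \eqref{W-two}, \eqref{edges}
and \eqref{omega}, the one-sided values of $\partial\log W_\pm$ are as
follows:
\[
\begin{array}{c|cc}
&\text{side piece}&\text{central piece}\\ \hline
\mathcal E_1&4(1+\mathrm{err})&4(1\mp s^{-1/2}+\mathrm{err})\\[2pt]
\mathcal E_2&4ps^{-1}(1+\mathrm{err})&\quad4ps^{-1}(1\mp s^{-1/2}+\mathrm{err})
\end{array}
\]
In the last entry we used that $r^2\Gamma_m^2\leq Cs^{-7}mB$ on
$\mathcal E_2$, so that the quotient of the two expressions in \eqref{W-two}
is $2B(1+\mathrm{err})/A$. The agreement of the leading terms in the second
row is what determines $p$, and hence $\kappa$.

Let $v=v_0-W_\pm$, and let $\mathbf n$ be the unit normal to an edge pointing
into the central region. The leaves cross the edge transversally in this
direction. Since $v$ is continuous, its gradient jumps by a multiple of
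$\mathbf n$, and the table shows that this multiple has the sign $\pm$. By
monotonicity the jump of $\mathbf V[v]\cdot\mathbf n$ has the same sign. Thus
$\pm\N v\geq0$ in distributions, which proves (i).

Next we show that $W_-\leq W_+$. For given $(r,m)$, the value of $h$ in
\eqref{central} is larger for the sign $+$. The central region of $W_+$ is
therefore displaced toward $\Q_1$ relative to that of $W_-$, and there are
three cases.

Suppose first that a point lies in both central regions. By concavity in $m$,
\[
U_\pm(r,h)=\max_{m_1(r)\leq m\leq m_2(r)}
\Bigl(\Gamma_\pm(r,m)-\frac{m^2}{r^2}-2mh\Bigr).
\]
Since $\Gamma_-\leq\Gamma_+$, we have $W_-\leq W_+$.

Suppose next that the point lies in $\Q_1$, in the side region of $W_-$. By
\eqref{edges} and \eqref{FT},
\begin{equation}\label{F-size}
\log\frac1{F_\pm(\rho)}\sim\frac{s_\pm(\rho)}2
\sim c\,\mu_\pm^{-1/p}\rho^\kappa.
\end{equation}
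Hence $F_-\leq F_+$. Also $\Omega_-\leq\Omega_+$. This gives the inequality
if the point is in the side region of $W_+$. Otherwise, follow its leaf
outward to the edge of $W_-$. This arc lies in the central region of $W_+$,
where $\log t\simeq s$ and \eqref{W-one} gives
$\partial\log W_+\leq4-2s^{-1/2}$. On the same arc
$\partial\log W_-=4+O(1/s)$ by \eqref{omega}. Thus $W_+/W_-$ decreases along
the arc, and by the first case it is at least one at the outer endpoint.

Suppose finally that the point lies in $\Q_2$, in the side region of $W_+$.
The relations $W\sim2mA$, $\rho^{1+\gamma_2}\sim c'm$ and
$\log t\sim s/(4p)$ on $\mathcal E_2$ give
\begin{equation}\label{fast-side}
W_\pm\sim c\,\mu_\pm\rho^{1+\gamma_2}(\log\rho)^{p-1}\Omega_\pm(t)
\end{equation}
in the respective side regions, with the same $c$. Between the edges of $W_+$
and $W_-$, the variable $h$ changes by $O(s^p)$ at fixed $r$. Since
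$|m_h|\leq r^2$, the parameter $m$ of $W_-$ satisfies $m\sim m_2(r)$ there.
The same three relations thus hold in this strip, and so does
\eqref{fast-side} for $W_-$. Since $\mu_-<\mu_+$ and $\Omega_-\leq\Omega_+$,
we again have $W_-\leq W_+$.

In the side regions $v_0\simeq\rho^{n-1}tw_1$ and $\Omega\leq Ctw_1$, with
$\Omega\simeq tw_1$ for bounded $t$. Hence $W_+/v_0\leq CF^2$, and this
quotient has a positive lower bound on bounded sets. In the central region
$0<W_+\leq r^3$ and $v_0\simeq r^{n-1}$. This completes (ii). By
\eqref{edges}, $\log r\leq C\rho^\kappa$ on both edges. The set in (iii) is
therefore contained in the central region if its constant is large, and
Lemma~\ref{central-lemma} applies. Assertion (iv) follows from
\eqref{side}, \eqref{F-size} and Lemma~\ref{central-lemma}.
\end{proof}

\section{Superexponential growth}\label{sec-growth}

In this section we solve the conjugate equation between the barriers and
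recover the growth of $u$. The barriers are not defined near the origin, so
at first they control the solution only up to an additive constant. This is
enough for compactness. We then remove the constant near the axis of $\Q_1$,
where $W_+$ is very small.

Let $K$ be the maximum of $v_0$ on $\overline{\Q(R_0)}$. For each integer
$j>R_0$, choose $\varepsilon_j\in(0,1)$ such that $\varepsilon_jv_0\leq W_+$
on $\{|X|=j\}$. Define $W_j^\sharp=\varepsilon_jv_0$ for $|X|\leq R_0$, and
\[
W_j^\sharp=\max\{W_--K,\ \varepsilon_jv_0\}\qquad\text{for }R_0\leq|X|\leq j.
\]
The two definitions agree on $\{|X|=R_0\}$, where $W_-\leq v_0\leq K$. The
function $v_0-W_j^\sharp$ is strictly admissible. Let $u_j$ be the solution
in $B_j^n$ given by Lemma~\ref{dirichlet}, normalized by $u_j(0)=0$, and let
$v_j=v_0-W_j$ be its conjugate.

On $\{|X|=j\}$ we have $W_--K\leq W_j\leq W_+\leq v_0$. Comparison with the
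zero solution gives $v_j\geq0$, and we know that $v_j\leq v_0$. In particular
$0\leq W_j\leq K$ on $\{|X|=R_0\}$. Lemma~\ref{comparison} now gives
\begin{equation}\label{sandwich}
W_--K\leq W_j\leq W_++K\qquad(R_0\leq|X|\leq j).
\end{equation}

\begin{lemma}[Energy bound]\label{energy}
There is a constant $C$ such that, for every $L\geq1$ and all sufficiently
large $j$,
\[
\int_{B_L^n}|Du_j|\leq\exp(CL^\kappa).
\]
\end{lemma}

\begin{proof}
By Proposition~\ref{barriers}(iii) and \eqref{sandwich}, we can choose
$r_L=\exp(C_1L^\kappa)\geq2L$, with $C_1$ independent of $L$, such that
$W_j\geq1$ on $\{\rho\leq2L,\ r=r_L\}$ for large $j$. The region
\[
\mathcal P=\Q\cap\{\rho<2L,\ r<r_L\}
\]
contains $\Q(L)$ and is contained in $\Q(Cr_L)$. Let $\delta=r_L^{-C_2}$, and
set
\[
d_1=\sqrt\delta\,\min\{1,2-\rho/L\}\quad\text{in }\mathcal P,\qquad
d_2=c_0\bigl(\log(|X|/L)\bigr)_+\quad\text{in }\Q.
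\]
By \eqref{t-asymptotics}, $|\nabla\rho|\leq C\tb^{\gamma_2}$. For a large
$C_2$ independent of $L$ we therefore have $r|\nabla d_1|\leq c_0$ and
$\delta v_0\leq1$ in $\mathcal P$. By Lemma~\ref{cutoff}, the functions
\[
\overline v=(1-d_1^2)v_0,\qquad
\underline v=(1-\delta)(1-d_2^2)_+v_0
\]
are admissible. On $\partial\mathcal P$ we have $v_j\leq\overline v$, since
$d_1=0$ where $\rho=2L$, and $W_j\geq1\geq\delta v_0$ where $r=r_L$. Hence
$\min\{v_j,\overline v\}$, extended by $v_j$ outside $\mathcal P$, is
admissible. Let $\tilde v$ be the maximum of this function and
$\underline v$. Then $\tilde v$ is admissible and equals $(1-\delta)v_0$ in
$\Q(L)$. Since $v_j\geq0$, it equals $v_j$ outside $\Q(Cr_L)$.

Take $j>2Cr_L$ and put $V=\nabla^\perp u_j$. Since $V$ is divergence-free,
\eqref{convexity} gives
\[
0=\int_{\Q(Cr_L)}V\cdot(\nabla v_j-\nabla\tilde v)
\geq\int_{\Q(Cr_L)}\Bigl(\bigl(w-H(\nabla\tilde v)\bigr)N(V)-f(0)\,w\Bigr).
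\]
Thus $\delta\int_{\Q(L)}wN(V)\leq Cr_L^n$, which is the desired estimate.
\end{proof}

\begin{lemma}\label{near-axis}
For each $\varepsilon\in(0,1/2)$ there is $R_\varepsilon$, independent of
$j$, such that $W_j\leq2\varepsilon v_0$ in
$\Q_1\cap\{R_\varepsilon\leq|X|\leq j/4\}$.
\end{lemma}

\begin{proof}
Put $v_j^\lambda=\lambda^{1-n}v_j(\lambda\,\cdot)$. By \eqref{sandwich} and
Proposition~\ref{barriers}(ii), $v_j^\lambda\to v_0$ as $\lambda\to\infty$,
uniformly on $\{1/4\leq|X|\leq2\}$ and in $j\geq4\lambda$. It suffices to
prove that $v_j^\lambda\geq(1-2\varepsilon)v_0$ on $(0,1)\times\{1\}$ for
large $\lambda$. Away from the axis this follows from the uniform
convergence.

Near the axis we use a local subsolution. Let $N_0=N(1,0)$ and
$v_*=N_0\xi^{k+1}\zeta^l/(k+1)$. Then $H(N_0,0)=1$, and
$v_0=v_*(1+O(\xi))$ for $1/2\leq\zeta\leq3/2$. Choose a smooth function
$\chi$ with $|\chi|\leq1-\varepsilon$, $\chi(1)=1-\varepsilon$ and
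$\chi(1/2)=\chi(3/2)=-1/2$. For large $M$ consider
\[
\underline v=(\chi(\zeta)+M\xi)\,v_*\qquad
\text{in }(0,\xi_0)\times(1/2,3/2),\quad\xi_0=\frac\varepsilon{4M}.
\]
The vector $q=\nabla\underline v/w$ has components
\[
q_1=N_0\Bigl(\chi+\frac{k+2}{k+1}M\xi\Bigr),\qquad
q_2=\frac{N_0\xi}{k+1}\Bigl(\chi'+\frac l\zeta(\chi+M\xi)\Bigr).
\]
For large $M$ it stays in a fixed compact subset of $\{H<1\}$, on which
$-D^2\sqrt\Theta$ is bounded and uniformly positive. We have
$\partial_\xi q_1\geq N_0M$, while the other first derivatives of $q$ are
bounded independently of $M$. Thus $\N\underline v>0$ if $M$ is large.

We have $\underline v\leq0$ on the three sides $\xi=0$, $\zeta=1/2$ and
$\zeta=3/2$. For large $M$ we also have
$\underline v\leq(1-\varepsilon/2)v_0$ on the side $\xi=\xi_0$, and
$\underline v\geq(1-2\varepsilon)v_0$ on the segment $\zeta=1$. Fix such an
$M$. For large $\lambda$, Lemma~\ref{comparison} gives
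$v_j^\lambda\geq\underline v$ in the rectangle, which finishes the proof.
\end{proof}

\begin{proposition}\label{smallness}
Let $S$ and $F$ be as in Proposition~\ref{barriers}(iv). There is $\lambda>1$
such that, for all large $j$,
\[
W_j\leq CF(\rho/\lambda)^2v_0\qquad\text{in }\lambda S\cap\Q(j).
\]
\end{proposition}

\begin{proof}
Since $T$ is increasing, $\lambda S\subset S$. In $\lambda S$ consider
\[
\widehat W=\lambda^{n-1}W_+(\cdot/\lambda)
=\rho^{n-1}F(\rho/\lambda)^2\Omega(t).
\]
Then $v_0-\widehat W$ is a subsolution. Choose $\varepsilon\in(0,1/2)$ such
that $W_+\geq2\varepsilon v_0$ on the bounded arc $S\cap\{\rho=\rho_0\}$. Fix
$\lambda$ so large that $\lambda\rho_0\geq R_\varepsilon$,
$\lambda^{n-1}\geq2K$, and $\widehat W\geq2W_+$ in $\lambda S$. The last
condition can be met because $\log(1/F)\simeq\rho^\kappa$.

We claim that $W_j\leq\widehat W$ on the boundary of $\lambda S\cap\Q(j)$ for
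large $j$. On the axis both functions vanish. On $\{|X|=j\}$ we have
$W_j\leq W_+$. On $\{\rho=\lambda\rho_0\}$, Lemma~\ref{near-axis} gives
$W_j\leq2\varepsilon v_0\leq\widehat W$. On $\{t=T(\rho/\lambda)\}$ we have
$\widehat W\geq\lambda^{n-1}\geq2K$, so \eqref{sandwich} gives
$W_j\leq W_++K\leq\widehat W$. This proves the claim. By
Lemma~\ref{comparison}, $W_j\leq\widehat W\leq CF(\rho/\lambda)^2v_0$ in
$\lambda S\cap\Q(j)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Phi$ be given by Proposition~\ref{norm} and Lemma~\ref{extension}. By
Lemma~\ref{energy}, \eqref{oscillation} and \eqref{gradient-estimate}, a
subsequence of $u_j$ converges smoothly on compact sets to an invariant
entire solution $u$ with $u(0)=0$. Lemma~\ref{energy} and
\eqref{oscillation} also give the upper bound in \eqref{growth}.

Let $v=\lim v_j$ be the conjugate of $u$, and fix $\zeta>\lambda\rho_0$. At
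the point $(0,\zeta)$ we have $\rho=\zeta$ and
$\nabla^\perp u=(u_\zeta,0)$. By symmetry $q=Df(\nabla^\perp u)$ has the form
$(q_1,0)$ there, with $|q_1|<N_0$. Since $v$ and $v_0$ vanish on the axis,
Proposition~\ref{smallness} gives
\[
\frac{q_1}{N_0}=\lim_{\xi\to0}\frac{v(\xi,\zeta)}{v_0(\xi,\zeta)}
\geq1-CF(\zeta/\lambda)^2.
\]
Hence $\Theta(q)\leq CF(\zeta/\lambda)^2$. Since
$\partial_1\Theta(N_0,0)<0$, we conclude that for large $\zeta$
\[
u_\zeta(0,\zeta)=-\frac{\partial_1\Theta(q)}{2\sqrt{\Theta(q)}}
\geq\frac c{F(\zeta/\lambda)}\geq\exp(c\zeta^\kappa).
\]
Integration in $\zeta$ gives the lower bound in \eqref{growth}.

If $n\geq8$, take $k,l\geq3$. Then $\Phi$ can be chosen arbitrarily close,
uniformly on $\Sn^n$, to $(l|x|^2+k|y|^2+\tau^2)^{1/2}$. A fixed linear
change of variables in $\R^n$ turns the latter into the area integrand, and
it affects only the constants in \eqref{growth}. Finally, if differentiable
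convex functions converge locally uniformly, their gradients converge locally
uniformly on each open set where the limit is $C^1$. This gives closeness in
$C^1(\Sn^n)$.
\end{proof}

\begin{remark}
The construction needs $\gamma_2-\gamma_1=2$. Since $\gamma_1>0$ and
$\gamma_1+\gamma_2=n-3$, this forces $n\geq6$. We do not know whether all
entire solutions have polynomial growth when $n=4$ or $5$. We also do not
know whether entire solutions can grow arbitrarily fast in a fixed dimension.
For the integrands close to area we obtain no closeness in $C^2$, and the
polynomial growth question for the minimal surface equation itself is not
settled here.
\end{remark}

\end{document}
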